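\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\ep}{\varepsilon}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\dv}{{\rm div}\,}
\newcommand{\sm}{\sqrt{\mu}}
\newcommand{\tn}[1]{|||#1|||}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\K}{\mathcal K}
\newcommand{\T}{\mathcal T}
\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathbb L}
\newcommand{\pf}[1]{\medskip\noindent{\bf Proof#1.} }
\newcommand{\qed}{\hfill$\square$\medskip}

\begin{document}

\title{\large\bf Singular limit in stability and Hopf bifurcation for the Boltzmann equation at arbitrary Reynolds number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

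\begin{abstract}
\noindent
The hard-sphere Boltzmann equation with an external force and diffusely reflecting walls is studied for small Knudsen number near a steady Navier--Stokes flow of arbitrary size. The resolvent of the linearized kinetic operator is estimated on a half-plane, uniformly in the Knudsen number. As a consequence, the steady kinetic state is nonlinearly stable or unstable according to the spectrum of the incompressible linearization, and every nondegenerate Hopf bifurcation of the incompressible system is a limit of Hopf bifurcations of the Boltzmann equation. In particular, kinetic Couette flow is stable at every Reynolds number, and Tollmien--Schlichting waves bifurcate from kinetic Poiseuille flow.
\end{abstract}

\section{Introduction}

We study the stability and bifurcation of steady solutions of the Boltzmann equation for hard spheres in the diffusive scaling:
\begin{equation}\label{boltz}
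\ep\partial_tF+v\cdot\nabla_xF+\ep^2\Phi\cdot\nabla_vF=\frac{s}{\ep}Q(F,F).
\end{equation}
The unknown $F=F(t,x,v)\ge0$ is the density of particles with position $x\in\Omega$ and velocity $v\in\R^3$. The field $\Phi=\Phi(x)$ is an external force and $Q$ is the collision operator. The Mach number is $\ep$ and the Knudsen number is $\ep/s$, so that $s>0$ is proportional to the Reynolds number.

The domain $\Omega$ is bounded and connected, with smooth boundary and outer normal $n$. It lies in $\R^3$, or in a quotient of $\R^3$ that is periodic in one or two directions. For $x\in\partial\Omega$ and $v\cdot n<0$ we impose diffuse reflection:
\begin{equation}\label{bc}
F=M_w\int_{v'\cdot n>0}F\,(v'\cdot n)\,dv',\qquad
M_w=\frac{1}{2\pi T_w^2}\exp\Big(-\frac{|v-\ep U|^2}{2T_w}\Big).
\end{equation}
Here $T_w=1+\ep\Theta$ and $U\cdot n=0$. The total mass is $|\Omega|$. The data $\Phi$, $U$, $\Theta$ are smooth and independent of time, and no restriction is placed on their size.

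As $\ep\to0$, the fluctuations of velocity and temperature formally satisfy
\begin{equation}\label{ns}
\begin{aligned}
&\partial_tu+u\cdot\nabla u+\nabla\pi=\tfrac{\eta}{s}\Delta u+\Phi,\qquad \dv u=0,\\
&\partial_t(\theta-\tfrac25\theta_\Omega)+u\cdot\nabla\theta=\tfrac{\chi}{s}\Delta\theta,\qquad (u,\theta)|_{\partial\Omega}=(U,\Theta).
\end{aligned}
\end{equation}
The constants $\eta,\chi>0$ are determined by $Q$, and $\theta_\Omega$ is the mean of $\theta$. The term $\theta_\Omega$ is due to the fixed total mass; compare \cite{BFO}. Our purpose is to decide whether the stability, the instability and the oscillations predicted by \eqref{ns} really occur for \eqref{boltz}--\eqref{bc}.

Let us recall what is known. Esposito, Guo, Kim and Marra \cite{EGKM2} constructed steady solutions in general domains, uniformly in $\ep$, and proved their stability, for $U=0$ and small $\Phi$, $\Theta$. Duan, Liu, Strain and Yang \cite{DLSY} proved the stability of three-dimensional Couette flow, uniformly in $\ep$, for small shear. They also pointed out the task of developing a kinetic counterpart of the hydrodynamic theory of stability and instability. At fixed Knudsen number, Couette flow with small wall data is treated in \cite{DLY,CZ}. In these works the steady state is treated as a small perturbation of a global equilibrium.

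Beyond this regime, Arkeryd and Nouri \cite{AN} obtained a stationary bifurcation of Taylor--Couette type. Arkeryd, Esposito, Marra and Nouri \cite{AEMN} proved the stability of two-dimensional B\'enard rolls near onset. The kinetic eigenvalue problem for parallel flows is also of current interest in fluid mechanics \cite{Th}. Time periodic solutions have been constructed when the data are themselves time periodic \cite{DWZ,DN}. We know of no general principle of linearized stability for \eqref{boltz}--\eqref{bc} in terms of \eqref{ns}, and of no Hopf bifurcation theorem for this problem.

We shall prove both. Fix any steady solution of \eqref{ns}, and let $\ep$ be small. If that solution is spectrally stable, the nearby kinetic steady state is nonlinearly stable, with a decay rate independent of $\ep$. If it is spectrally unstable, the kinetic state is nonlinearly unstable. If it undergoes a nondegenerate Hopf bifurcation as $s$ varies, then so does the kinetic state. The periodic solutions exist in an amplitude range independent of $\ep$, and they converge to those of \eqref{ns}. We do not treat the stability of marginal steady states or of the periodic solutions.

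The method comes from the work of Hsia, Kagei, Nishida and Teramoto \cite{HKNT} on the artificial compressible system for doubly diffusive convection. Two of their ideas are used. First, an $\ep$-weighted energy inequality leaves a lower order term, and this term is controlled by a resolvent bound on a vertical line and Plancherel's theorem. Second, the unknown frequency of a periodic solution is kept in the principal part of the operator, since a change of frequency is not a small perturbation.

The kinetic problem requires two further ingredients. One is a substitute for the $H^1$ estimate. We bound the hydrodynamic part in $H^1+\ep L^2$, uniformly in the spectral parameter $\lambda$. This builds on the test function method of \cite{EGKM1}, the $L^6$ estimate of \cite{EGKM2} and the $L^2$--$L^\infty$ method of \cite{Guo}. The other is the exclusion of acoustic eigenvalues, for which $|\lambda|\sim\ep^{-1}$. Their limits would solve the Helmholtz equation with zero Cauchy data. This is a spectral form of the damping of sound by boundary layers found in \cite{DGLM,JM}.

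Section 2 fixes the notation, and section 3 collects the facts needed about \eqref{ns}. The results are stated in section 4. The resolvent estimate is proved in section 5, stability and instability in section 6, and the bifurcation results in section 7.

\section{Preliminaries}

Absorbing a constant into $Q$, we take $s=1$ unless $s$ is displayed. Whatever is proved for $Q$ also holds for $sQ$. Constants $c$, $C$ are positive and do not depend on $\ep$ or $\lambda$, and $\ep$ is always small.

We write $\langle\cdot,\cdot\rangle$ and $|\cdot|_p$ for the inner product and norms in $v$. We write $(\cdot,\cdot)$, $\|\cdot\|$ and $\|\cdot\|_p$ for the $L^2$ product, $L^2$ norm and $L^p$ norm in $x$ or $(x,v)$. Let $\gamma_\pm=\{(x,v)\in\partial\Omega\times\R^3;\ \pm v\cdot n>0\}$. The $L^2$ norms for the measure $|v\cdot n|\,dS\,dv$ on $\gamma_\pm$ and on their union are $|\cdot|_\pm$ and $|\cdot|_\gamma$.

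Let $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$ and $w=(1+|v|^2)^2$. With $Q$ symmetrized, set
\[
\Gamma(f,h)=\mu^{-1/2}Q(\sm f,\sm h),\qquad Lh=-2\Gamma(\sm,h)=\nu h-Kh.
\]
Here $\nu\sim1+|v|$. We put $|h|_\nu=|\nu^{1/2}h|_2$ and $\|h\|_\nu=\|\nu^{1/2}h\|$. The kernel of $L$ consists of the functions
\[
a=\big(\rho+u\cdot v+\tfrac12\theta(|v|^2-3)\big)\sm ,
\]
which we identify with $(\rho,u,\theta)$; we put $p=\rho+\theta$. Let $P$ be the orthogonal projection on this kernel, and $h^\perp=h-Ph$. Then $P\Gamma=0$.

The following estimates are classical \cite{CIP,GPS,Guo}. In them $\Gamma_\pm$ are the gain and loss terms.
\begin{gather}
\langle Lh,h\rangle\ge c|h^\perp|_\nu^2,\qquad |\nu^{-1/2}Lh|_2\le C|h^\perp|_\nu,\label{L}\\
|\nu^{-1/2}\Gamma(f,h)|_2\le C|f|_\nu|h|_\nu,\qquad |\nu^{-1}w\Gamma_\pm(f,h)|_\infty\le C|wf|_\infty|wh|_\infty .\label{Gam}
\end{gather}
Moreover, $K$ and $2\Gamma_+(\sm,\cdot)$ are dominated by a positive integral operator $\mathbf K$ with the following property. For each $\delta>0$ there is $R$ such that
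\begin{equation}\label{Kk}
\big|w\mathbf K|h|\big|_\infty\le\delta|wh|_\infty+C_\delta\int_{|v|\le R}|h|\,dv .
\end{equation}

Set $A=(v\otimes v-\frac13|v|^2I)\sm$ and $B=\frac12v(|v|^2-5)\sm$, and let $\hat A=L^{-1}A$, $\hat B=L^{-1}B$. If $a=a(x,v)$ lies in the kernel of $L$ and $\dv u=0$, then \cite{BGL}
\begin{equation}\label{burn}
\begin{aligned}
\langle\Gamma(a,a),\hat A\rangle&=u\otimes u-\tfrac13(u\cdot u)I,&\langle v\cdot\nabla a,\hat A\rangle&=\eta(\nabla u+\nabla u^\top),\\
\langle\Gamma(a,a),\hat B\rangle&=\tfrac52u\theta,&\langle v\cdot\nabla a,\hat B\rangle&=\tfrac52\chi\nabla\theta .
\end{aligned}
\end{equation}

Define
\begin{gather*}
\T h=v\cdot\nabla_xh+\ep^2\Phi\cdot\nabla_vh-\tfrac12\ep^2(\Phi\cdot v)h,\\
z(h)=\sqrt{2\pi}\int_{v\cdot n>0}h\sm\,(v\cdot n)\,dv,\qquad P_\gamma h=z(h)\sm .
\end{gather*}
For $F=\mu+\ep\sm f$, the problem \eqref{boltz}--\eqref{bc} becomes
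\begin{equation}\label{f}
\begin{aligned}
&\ep\partial_tf+\T f+s\ep^{-1}Lf=s\Gamma(f,f)+\ep\Phi\cdot v\sm,\\
&f|_{\gamma_-}=P_\gamma f+m_\ep(1+\ep z(f)),\qquad \textstyle\iint f\sm\,dx\,dv=0,
\end{aligned}
\end{equation}
where $m_\ep=(M_w/\sqrt{2\pi}-\mu)/(\ep\sm)$. Taylor's formula gives
\[
\sup w|m_\ep-m_0|\le C\ep,\qquad m_0=\big(U\cdot v+\tfrac12\Theta(|v|^2-4)\big)\sm .
\]
We say that $g$ has \emph{zero mass} if $\iint g\sm=0$. A function $r$ on $\gamma_-$ has \emph{zero flux} if $\int_{v\cdot n<0}r\sm\,(v\cdot n)\,dv=0$ on $\partial\Omega$. Both $m_\ep$ and $m_0$ have zero flux.

We now introduce the norms with $\ep$ weights. For $a=(\rho,u,\theta)$ let
\[
\|a\|_{1,\ep}^2=\inf\{\|a'\|_{H^1}^2+\ep^{-2}\|a''\|^2;\ a=a'+a''\}.
\]
This is a Hilbert norm. We set
\begin{gather*}
\tn h^2=\|Ph\|_{1,\ep}^2+\ep^{-2}\|h^\perp\|_\nu^2+\|z(h)\|_{L^2(\partial\Omega)}^2,\\
\|h\|_{X_\infty}=\|wh\|_\infty+\|z(h)\|_{L^\infty(\partial\Omega)},\qquad \|h\|_X=\tn h+\ep^{1/2}\|h\|_{X_\infty},\\
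\D(h)=\ep^{-1}\|h^\perp\|_\nu+\ep^{-1/2}|h-P_\gamma h|_\gamma .
\end{gather*}
The Banach space $X$ consists of the pairs $(h,z)$ of finite norm for which $h$ has zero mass. For solutions we always have $z=z(h)$, and we suppress $z$. Note that
\begin{equation}\label{split}
h=a'+h'',\qquad \|a'\|_{H^1}+\ep^{-1}\|h''\|_\nu\le C\tn h,
\end{equation}
for some $a'$ in the kernel of $L$. In particular $\|h\|_\nu\le C\tn h$.

Data are pairs $G=(g,r)$, where $g$ has zero mass and $r$ has zero flux. We write $g$ for $(g,0)$. The space $Y$ has the norm $\|G\|_Y=\|G\|_{Y_2}+\ep^{1/2}\|G\|_{Y_\infty}$, where
\begin{gather*}
\|G\|_{Y_2}^2=\|\nu^{-1/2}g^\perp\|^2+\ep^{-2}\|Pg\|^2+\ep^{-1}|r|_-^2,\\
\|G\|_{Y_\infty}=\ep\|\nu^{-1}wg\|_\infty+\|wr\|_{L^\infty(\gamma_-)} .
\end{gather*}
These definitions, \eqref{L} and \eqref{Kk} give
\begin{equation}\label{triv}
\|\ep h\|_{Y_2}\le C\|h\|,\qquad\|\ep h\|_Y+\|\ep^{-1}Lh\|_Y\le C\|h\|_X .
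\end{equation}

The basic operator is
\[
\A(\lambda)h=\big(\ep\lambda h+\T h+\ep^{-1}Lh,\ h|_{\gamma_-}-P_\gamma h\big).
\]
Solutions with $wh$ bounded are understood in the form integrated along characteristics. A solution has \emph{finite energy} if $\nu^{1/2}h$ and $\nu^{-1/2}\T h$ are in $L^2$ and $|h|_\gamma<\infty$. Bounded solutions have finite energy, and Green's formula holds in the finite energy class; see \cite{BP,EGKM2}. Solutions have zero mass unless the contrary is said.

\section{Spectrum of the linearized operator for the incompressible system}

Fix a smooth steady solution $(u^0,\theta^0)$ of \eqref{ns} with $s=1$, and put $a^0=(\theta^0_\Omega-\theta^0,u^0,\theta^0)$. A direct computation gives
\begin{equation}\label{a0}
P(v\cdot\nabla a^0)=0,\qquad \A(0)a^0=(\T a^0,m_0).
\end{equation}
Let $\mathbb P$ be the Helmholtz projection. With the no-slip condition, define
\[
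\LL u=\mathbb P(-\eta\Delta u+u^0\cdot\nabla u+u\cdot\nabla u^0).
\]
We denote the spectrum of $-\LL$ by $\Sigma$. Since $\LL$ is sectorial with compact resolvent, each half-plane $\re\lambda\ge-\kappa$ contains finitely many points of $\Sigma$, and they are eigenvalues.

The temperature contributes no spectrum near the imaginary axis. Suppose that $\theta\in H^1_0$ and
\begin{equation}\label{theta}
\lambda(\theta-\tfrac25\theta_\Omega)-\chi\Delta\theta+u^0\cdot\nabla\theta=0.
\end{equation}
Then $\re\lambda\,(\|\theta\|^2-\frac25|\Omega||\theta_\Omega|^2)+\chi\|\nabla\theta\|^2=0$. Hence $\theta=0$ if $\re\lambda\ge-\kappa_0$ and $\kappa_0>0$ is small.

If $0\notin\Sigma$, then $a^0$ continues to a branch $a^0_s$ of steady solutions for $s$ near $1$, which is locally unique in $H^1$. Let $\LL_s$ be the linearized operator along this branch. The classical hypothesis for Hopf bifurcation \cite{JS} is the following.

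\medskip\noindent
{\bf (H)} For some $\omega_0>0$, $i\omega_0$ is an algebraically simple eigenvalue of $-\LL$, and $ij\omega_0\notin\Sigma$ for all integers $j\ne\pm1$. The eigenvalue $\lambda(s)$ of $-\LL_s$ with $\lambda(1)=i\omega_0$ satisfies $\re\lambda'(1)\neq0$.

\medskip
Under (H) we choose $\varphi$ and $\varphi^*$ with $(i\omega_0+\LL)\varphi=0$, $(-i\omega_0+\LL^*)\varphi^*=0$ and $(\varphi,\varphi^*)=1$. We put $[h]_+=(u,\varphi^*)$, where $Ph=(\rho,u,\theta)$.

For the applications, a \emph{channel} is a domain $\{|x_2|<1\}$ that is periodic in $x_1$ and $x_3$. We quote two results.

\begin{prop}\label{known}
{\rm(i) (Romanov \cite{Ro}, with Squire's transformation.)} For the Couette flow $u^0=U_0x_2e_1$ in any channel and any $U_0\in\R$, we have $\Sigma\subset\{\re\lambda<0\}$.

{\rm(ii) (Li, Wang and Zhang \cite[Theorems 1.1, 1.2 and Remark 1.5]{LWZ}.)} Consider the Orr--Sommerfeld problem for the profile $1-x_2^2$ on $(-1,1)$, with no-slip conditions and Reynolds number $\mathcal R$. For each sufficiently small wave number $\alpha>0$ there is $\mathcal R_*$ at which it has a simple real eigenvalue (wave speed) $c_*>0$. Its continuation $c(\mathcal R)$ satisfies ${\rm Im}\,c'(\mathcal R_*)\ne0$. At $\mathcal R_*$, the number $c_*$ is not an eigenvalue for the wave numbers $j\alpha$, $|j|\ge2$.
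\end{prop}

Proposition \ref{known} is used only in Corollary \ref{cor}.

\section{Main results}

We call $f^\ep\in X$ an \emph{approximating family} if $\|f^\ep\|_X$ is bounded and $\|f^\ep-a^0\|\to0$ as $\ep\to0$. The linearization of \eqref{f} at $f^\ep$ is
\[
\B(\lambda)=\A(\lambda)-\K,\qquad \K h=\big(2\Gamma(f^\ep,h),\ \ep m_\ep z(h)\big).
\]
We call $\lambda$ an eigenvalue if $\B(\lambda)h=0$ for some $h\in X\setminus\{0\}$. Our first result describes the spectrum in a whole half-plane.

\begin{thm}\label{res}
There is $\kappa_0>0$ such that the following holds for every approximating family.

{\rm(i)} Let $\Lambda\subset\{\re\lambda\ge-\kappa_0\}$ be closed and disjoint from $\Sigma$. There are $\ep_0$ and $C$ such that, for $\ep\le\ep_0$, $\lambda\in\Lambda$ and $G\in Y$, the equation $\B(\lambda)h=G$ has a unique solution $h\in X$, and
\[
\|h\|_X\le C\|G\|_Y .
\]
For data of finite $Y_2$ norm, every finite energy solution satisfies $\tn h\le C\|G\|_{Y_2}$.

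{\rm(ii)} Every $\lambda_0\in\Sigma$ with $\re\lambda_0>-\kappa_0$ is the limit, as $\ep\to0$, of eigenvalues $\lambda^\ep$ of $\B$.
\end{thm}

The next lemma is preparatory. It supplies the steady states whose dynamics we study.

\begin{lem}\label{steady}
Suppose that $0\notin\Sigma$. For small $\ep$, problem \eqref{f} has steady solutions $f^\ep_s\in X$ which are holomorphic in $s$ and uniformly bounded on a disc about $s=1$ independent of $\ep$. For real $s$ they are real, the corresponding $F$ is nonnegative, and $\|f^\ep_s-a^0_s\|\to0$.
\end{lem}

We now state the principle of linearized stability. We write $f=f^\ep+h$ and $\|h\|_*=\|h\|+\ep^{3/2}\|wh\|_\infty$.

\begin{thm}\label{stab}
Let $f^\ep$ be an approximating family of real steady solutions of \eqref{f}.

{\rm(i)} Suppose that $\Sigma\subset\{\re\lambda<-\kappa\}$, where $0<\kappa\le\kappa_0$. There are $\delta$, $\ep_0$ and $C$ such that the following holds for $\ep\le\ep_0$ and real $h_0$ of zero mass.
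\begin{itemize}
\item[\rm(a)] If $\|h_0\|_*\le\delta\ep^{1/2}$, then \eqref{f} has a global solution with $h(0)=h_0$, and $\|h(t)\|_*\le Ce^{-\kappa t}\|h_0\|_*$.
\item[\rm(b)] If $\ep h_1+\B(0)h_0=\Gamma(h_0,h_0)$ and $\|h_0\|_X+\|h_1\|_*\le\delta$, then \eqref{f} has a global solution with $h(0)=h_0$, and
\[
\|h(t)\|_X\le Ce^{-\kappa t}(\|h_0\|_X+\|h_1\|_*).
\]
\end{itemize}
In both cases $F(0)\ge0$ implies $F(t)\ge0$.

{\rm(ii)} Suppose that $\sigma_*=\max\{\re\lambda;\ \lambda\in\Sigma\}>0$. There are $c$, $\ep_0$ and $C$ such that, for $\ep\le\ep_0$, \eqref{f} has a solution on $-\infty<t\le0$ with
\[
F\ge0,\qquad\|h(t)\|_X\le Ce^{\sigma_*t/2},\qquad\|Ph(0)\|\ge c .
\]
\end{thm}

Part (a) gives asymptotic stability for an open set of data, which shrinks with $\ep$. In part (b) we have $h_1=\partial_th(0)$. This is a preparation condition of the kind used in \cite{EGKM2}, and the permitted size does not depend on $\ep$.

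We turn to time periodic solutions.

\begin{thm}\label{hopf}
Assume {\rm(H)}. There are $\beta_0$, $\ep_0$ and $C$ with the following property. For $\ep\le\ep_0$ and $|\beta|\le\beta_0$ there are numbers $s=s^\ep(\beta)$ and $\omega=\omega^\ep(\beta)$, Lipschitz in $\beta$ uniformly in $\ep$, and a real solution of \eqref{f} of the form
\[
f=f^\ep_s+\beta\sum_{j\in\mathbb Z}k_je^{ij\omega t},\qquad \sum_j(1+|j|)\|k_j\|_X\le C,\qquad[k_1]_+=1 .
\]
It satisfies $F\ge0$, and for $\beta\neq0$ its minimal period is $2\pi/\omega$. The number $i\omega^\ep(0)$ is an eigenvalue of the linearization at $s=s^\ep(0)$.

As $\ep\to0$, the quantities $s$, $\omega$ and $(k_j)\in\ell^1(\mathbb Z;L^2)$ converge, uniformly in $\beta$, to those of the Hopf branch of \eqref{ns} with the same normalization. In particular $(s^\ep(0),\omega^\ep(0))\to(1,\omega_0)$.
\end{thm}

\begin{cor}\label{cor}
{\rm(i)} In any channel, let $\Phi=0$ and $U=\pm U_0e_1$ on $x_2=\pm1$. For every $U_0$ and $\Theta$, and for small $\ep$, the kinetic Couette flow is stable in the sense of Theorem {\rm\ref{stab}(i)}.

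{\rm(ii)} Let $\alpha$, $\mathcal R_*$ and $c_*$ be as in Proposition {\rm\ref{known}(ii)}. Take a channel with $x_1$-period $2\pi/\alpha$, and let $U=0$, $\Theta=0$, $\Phi=2\eta^2\mathcal R_*e_1$. For small $\ep$, a branch of nonnegative, nonstationary travelling waves $F(x_1-\omega t/\alpha,x_2,v)$ bifurcates from the kinetic Poiseuille flow. It has all the properties in Theorem {\rm\ref{hopf}}, with $\omega_0=\alpha\eta\mathcal R_*c_*$. For each $s$ close to $1$ on one side of $1$, and for small $\ep$, the kinetic Poiseuille flow is unstable in the sense of Theorem {\rm\ref{stab}(ii)}.
\end{cor}

\section{Proof of Theorem \ref{res}}

We first treat the operator $\A(\lambda)$.

\begin{lem}\label{basic}
There is $\kappa_0\in(0,1]$ such that, for $\re\lambda\ge-\kappa_0$, every finite energy solution of $\A(\lambda)h=G$ satisfies
\[
\tn h+\D(h)\le C\|G\|_{Y_2}.
\]
For $G\in Y$ there is a unique solution $h=S(\lambda)G\in X$, and $\|h\|_X\le C\|G\|_Y$.
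\end{lem}

We take $\kappa_0$ so small that the conclusion after \eqref{theta} also holds. Lemma \ref{basic} rests on the next two estimates.

\begin{lem}\label{macro}
Let $\zeta\in\mathbb C$, and let $h$ be a finite energy solution of $\zeta h+\T h=g_*$. Put $D=\|\nu^{-1/2}g_*\|+\D(h)$. Then $Ph=a'+a''$, where $u',\theta'\in H^1_0$ and
\begin{gather}
\|a'\|_{H^1}+\ep^{-1}\|a''\|+\min\{|\zeta|,\ep^{-1}\}\|Ph\|\le CD,\label{m1}\\
\|z(h)\|_{L^2(\partial\Omega)}^2\le C(1+|\re\zeta|)\|h\|^2+CD\|h\|.\label{m2}
\end{gather}
\end{lem}

\pf{} We may add $\ep^2\|h\|$ to $D$, since \eqref{m1} then allows this term to be absorbed. Write $Ph=(\rho,u,\theta)$, and set
\[
\ell=\min\{\ep,|\zeta|^{-1}\},\qquad D'=\ep D/\ell .
\]
Then $\ell|\zeta|\le1$, $D\le D'$, $\ep D=\ell D'$ and $\ep^{1/2}D\le\ell^{1/2}D'$.

Let $\psi$ be a linear combination of fixed functions of the form (polynomial in $v$)$\,\sm$, with coefficients $\phi\in H^1(\Omega)$. Assume that $\langle(v\cdot n)\sm,\psi\rangle=0$ on $\partial\Omega$. Then $P_\gamma h$ does not contribute to the boundary term in Green's formula. Since $\ell^{1/2}\|\phi\|_{L^2(\partial\Omega)}\le C(\|\phi\|+\ell\|\nabla\phi\|)$, we obtain
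\begin{equation}\label{weak}
|\zeta(Ph,\psi)-(Ph,v\cdot\nabla\psi)|\le CD'(\|\phi\|+\ell\|\nabla\phi\|).
\end{equation}

Let $\mathbb Du$ be the trace-free symmetric gradient. Define $\theta',u'\in H^2\cap H^1_0$ by
\[
\theta'-\ell^2\Delta\theta'=\theta,\qquad u'-\ell^2\dv\mathbb Du'=u.
\]
The functions $\psi=B\cdot\nabla\theta'$ and $\psi=A:\mathbb Du'$ are allowed in \eqref{weak}, and $(Ph,\psi)=0$ for both. The corresponding values of $-(Ph,v\cdot\nabla\psi)$ are
\[
\tfrac52(\|\nabla\theta'\|^2+\ell^2\|\Delta\theta'\|^2)\quad\text{and}\quad2(\|\mathbb Du'\|^2+\ell^2\|\dv\mathbb Du'\|^2).
\]
We have $2\|\mathbb Du'\|^2\ge\|\nabla u'\|^2$, and $H^2$ regularity holds for $\Delta$ and for the Lam\'e operator $\dv\mathbb D$. Hence, with $u''=u-u'$ and $\theta''=\theta-\theta'$,
\begin{equation}\label{ut}
\|(u',\theta')\|_{H^1}+\ell^{-1}\|(u'',\theta'')\|\le CD'.
\end{equation}

The momentum equation reads
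\[
\nabla p=\big(\langle g_*,v\sm\rangle+\ep^2\Phi\rho-\zeta u\big)-\dv\langle h^\perp,A\rangle .
\]
Solve the Dirichlet problem for the Stokes system separately for the two terms on the right, which lie in $L^2$ and $H^{-1}$. By uniqueness, the two pressures add up to $p$ minus its mean. That mean is $\theta_\Omega$, because $h$ has zero mass. Thus $p=p'+p''$, with
\[
\|p'\|_{H^1}\le C(D'+|\zeta|\|u\|),\qquad\|p''\|\le C\ell D'.
\]
Put $a'=(p'-\theta',u',\theta')$ and $a''=Ph-a'$. Then
\begin{equation}\label{aa}
\|a'\|_{H^1}\le C(D'+|\zeta|\|a'\|),\qquad\|a''\|\le C\ell D'.
\end{equation}

Since $u'=0$ on $\partial\Omega$, we may take $\psi=a'$ in \eqref{weak}. We have
\[
(Ph,v\cdot\nabla a')=(p,\dv u')-(\dv u',p')+(u'',\nabla p').
\]
By \eqref{ut} and \eqref{aa}, this is $O(D'(\|a'\|+\ell D'))$, and so is the right side of \eqref{weak}. Therefore
\[
|\zeta|\|a'\|^2\le CD'(\|a'\|+\ell D').
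\]
Multiplying by $|\zeta|$, we find $|\zeta|\|a'\|\le CD'$. Consequently
\[
\|a'\|_{H^1}+\ell^{-1}\|a''\|+|\zeta|\|Ph\|\le CD'.
\]
If $|\zeta|\le\ep^{-1}$, this is \eqref{m1}. Otherwise it gives $\|Ph\|\le C\ep D$, and we use instead the decomposition $a'=0$, $a''=Ph$.

For \eqref{m2}, extend $n$ smoothly, multiply the equation by $(v\cdot n)(1+|v|^2)^{-1}\bar h$, and take the real part. This bounds
\[
\int_{\partial\Omega}\int_{\R^3}(v\cdot n)^2(1+|v|^2)^{-1}|h|^2\,dv\,dS
\]
by the right side of \eqref{m2}. The Schwarz inequality in $v$ gives the result. \qed

\begin{lem}\label{infty}
Let $\re\lambda\ge-1$. Let $h$ be a bounded solution of $\ep\partial_th+\A(\lambda)h=G$ on $(t_0,t_1)$, where $t_0\ge-\infty$. Then
\[
\sup_t\|h\|_{X_\infty}\le C\Big(\|wh(t_0)\|_\infty+\sup_t\|G\|_{Y_\infty}+\sup_t\min\{\ep^{-\frac32}\|h\|,\ep^{-\frac12}\tn h\}\Big).
\]
The first term on the right is omitted if $t_0=-\infty$. No mass or flux condition is needed, and $K$ and $P_\gamma$ may be multiplied by any number in $[0,1]$.
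\end{lem}

\pf{} Denote the left side by $M$, and the sum of the first two terms on the right by $M_0$. Use the variables $\tau=t/\ep^2$ and $y=x/\ep$. Let $N$ be the supremum, over $\tau$ and over unit balls in $y$, of the $L^2$ norm of $h(\tau)$ on (ball)$\,\times\R^3$, with $h$ extended by zero. By \eqref{split} and $H^1\subset L^6$, $N$ is bounded by a constant times the last term of the asserted estimate.

Extend $\Phi$ smoothly with bounded derivatives. Let $(y_\sigma,v_\sigma)$ be the backward characteristic from $(y,v)$, so that $\dot y_\sigma=-v_\sigma$ and $\dot v_\sigma=-\ep^3\Phi(\ep y_\sigma)$. Let $\sigma_b\le\infty$ be the time at which it reaches the wall or the initial time, and let $1_b$ indicate the first case. Along the characteristic, $wh$ is damped at a rate of at least $\nu/2\ge\nu_0>0$. Hence
\begin{equation}\label{duh}
w|h|\le CM_0+C1_be^{-\nu_0\sigma_b}\sup|z(h)|+\int_0^{\sigma_b}e^{-\nu_0\sigma}(w\mathbf K|h|)(\tau-\sigma,y_\sigma,v_\sigma)\,d\sigma .
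\end{equation}

Let $m(v)\ge0$ be bounded and integrable, and let $\delta>0$. We claim that the last term of \eqref{duh}, integrated against $m\,dv$, is at most $\delta M+C_{\delta,m}N$ for small $\ep$. By \eqref{Kk}, up to a small multiple of $M$ we may replace $w\mathbf K|h|$ by $C\int_{|v'|\le R}|h|\,dv'$. Up to another small multiple of $M$, we may then restrict to $\delta_1\le\sigma\le\delta_1^{-1}$ and $|v|\le\delta_1^{-1}$. For such $\sigma$ we have $\partial_vy_\sigma=-\sigma(I+O(\ep^4\sigma^2))$. So $v\mapsto y_\sigma$ is injective, with Jacobian at least $\delta_1^3/2$ and with range in a ball of radius $C\delta_1^{-2}$. Changing variables proves the claim.

Now let $y$ be on the wall, and integrate \eqref{duh} against $\sm(v\cdot n)_+\,dv$. If $y_{\sigma_b}$ is also on the wall, then $|n\cdot(y_{\sigma_b}-y)|\le C\ep|y_{\sigma_b}-y|^2$. For $\sigma_b,|v|\le\delta_1^{-1}$ this forces $v\cdot n\le C_{\delta_1}\ep$. Therefore
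\begin{equation}\label{bounce}
\sup_{\tau,y}\int_{v\cdot n>0}1_be^{-\nu_0\sigma_b}\sm\,(v\cdot n)\,dv\to0\qquad(\ep\to0).
\end{equation}
It follows that $\sup|z(h)|\le\delta M+C_\delta(M_0+N)$ for every $\delta$, if $\ep$ is small. Next integrate \eqref{duh} over $|v|\le R$. For every $R$ and $\delta$ we get
\[
\sup_{\tau,y}\int_{|v|\le R}|h|\,dv\le\delta M+C_{\delta,R}(M_0+N).
\]
Inserting these two bounds in \eqref{Kk} and \eqref{duh} gives $M\le\frac12M+C(M_0+N)$. \qed

\pf{ of Lemma \ref{basic}} Since $r$ has zero flux, it is orthogonal to $P_\gamma h$ on $\gamma_-$. Green's formula therefore gives
\begin{equation}\label{en}
\begin{split}
\re\lambda\|h\|^2+\ep^{-2}(Lh,h)+\tfrac1{2\ep}\big(|h-P_\gamma h|_+^2-|r|_-^2\big)\\
=\ep^{-1}\re(g,h)+\tfrac\ep2((\Phi\cdot v)h,h).
\end{split}
\end{equation}
Put $\lambda_+=\max\{\re\lambda,0\}$. By \eqref{L},
\[
\lambda_+\|h\|^2+c\D(h)^2\le C(\kappa_0+\ep)\tn h^2+C\|G\|_{Y_2}(\|G\|_{Y_2}+\tn h).
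\]
Lemma \ref{macro}, with $\zeta=\ep\lambda$ and $g_*=g-\ep^{-1}Lh$, gives
\[
\tn h^2\le C\big(\D(h)^2+\|G\|_{Y_2}^2+\lambda_+\|h\|^2\big).
\]
For small $\kappa_0$ these two inequalities prove the first estimate. The estimate in $X$ then follows from Lemma \ref{infty}.

For existence, fix $\ep$ and let $\lambda=1$. Replace $K$ and $P_\gamma$ by $\sigma K$ and $\sigma P_\gamma$, $0\le\sigma\le1$, and allow all data with $\|G\|_{Y_\infty}<\infty$. For $\sigma=0$ the solution is given by integration along characteristics. Since $\nu-\sigma K=(1-\sigma)\nu+\sigma L$ and $|P_\gamma h|_-\le|h|_+$, Green's formula yields
\[
\|h\|^2\le C_\ep\|G\|_{Y_\infty}(\|G\|_{Y_\infty}+\|h\|_{X_\infty}).
\]
With Lemma \ref{infty}, this bounds $\|h\|_{X_\infty}$ uniformly in $\sigma$. The method of continuity gives solvability for $\sigma=1$. If $G\in Y$, integration against $\sm$ shows that $h$ has zero mass. Finally, by \eqref{triv} and the uniform estimate, Neumann series of a fixed radius extend $S(\lambda)$ to the whole half-plane. \qed

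The next lemma identifies limits. It is here that acoustic modes are excluded.

\begin{lem}\label{lim}
Let $\ep_n\to0$ and $\re\lambda_n\ge-\kappa_0$. Let $h_n$ be finite energy solutions of $\A(\lambda_n)h_n=(g_n,r_n)$, with data bounded in $Y_2$. Along a subsequence $\|h_n-a\|_\nu\to0$, where $a=(\rho,u,\theta)\in H^1$ and $u,\theta\in H^1_0$.

{\rm(i)} If $|\lambda_n|\to\infty$, then $a=0$.

{\rm(ii)} Suppose that $\lambda_n\to\lambda$, $\ep_n^{-1}Pg_n\rightharpoonup g^0$ and $g_n^\perp\rightharpoonup g^1$. Then $\dv u=0$, $\rho=\theta_\Omega-\theta$, and
\begin{align*}
\lambda u-\eta\Delta u+\nabla\pi&=\langle g^0,v\sm\rangle-\dv\langle g^1,\hat A\rangle,\\
\lambda(\tfrac52\theta-\theta_\Omega)-\tfrac52\chi\Delta\theta&=\langle g^0,\tfrac12(|v|^2-5)\sm\rangle-\dv\langle g^1,\hat B\rangle .
\end{align*}
\end{lem}

\pf{} The convergence follows from Lemmas \ref{basic} and \ref{macro} and Rellich's theorem. We may also assume that $\xi_n=\ep_n^{-1}h_n^\perp\rightharpoonup\xi$. Omitting $n$, the conservation laws are
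\begin{align}
\ep\lambda\rho+\dv u&=\langle g,\sm\rangle,\label{c1}\\
\ep\lambda u+\nabla p+\ep\,\dv\langle\xi,A\rangle&=\langle g,v\sm\rangle+\ep^2\Phi\rho,\label{c2}\\
\ep\lambda(\tfrac32\theta-\rho)+\ep\,\dv\langle\xi,B\rangle&=\langle g,\tfrac12(|v|^2-5)\sm\rangle+\ep^2\Phi\cdot u .\label{c3}
\end{align}
Their right sides are $O(\ep)$ in $L^2$.

(i) If $\ep_n|\lambda_n|\to\infty$, then $a=0$ by \eqref{m1}. So assume that $\ep_n\lambda_n\to\zeta\in\mathbb C$. Divide \eqref{c2} and \eqref{c3} by $\ep_n\lambda_n$, and test \eqref{c2} with solenoidal fields. In the limit, $\mathbb Pu=0$ and $\rho=\frac32\theta$. Without this division, \eqref{c1} and \eqref{c2} give
\[
\zeta\rho+\dv u=0,\qquad\zeta u+\nabla p=0 .
\]
Hence $p=\frac52\theta\in H^1_0$ and $\nabla p=-\zeta u\in H^1_0$. Also $\Delta p=\frac35\zeta^2p$. The extension of $p$ by zero solves this equation in the whole ambient space, which has a nonperiodic direction. Taking the Fourier transform, we get $p=0$. Thus $\rho=\theta=0$ and $\dv u=0$, so that $u=\mathbb Pu=0$.

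(ii) Now \eqref{c1} and \eqref{c2} give $\dv u=0$ and $\nabla p=0$ in the limit. Since $a$ has zero mass, $p=\theta_\Omega$. The limit of the kinetic equation in distributions is $L\xi=g^1-v\cdot\nabla a$. By \eqref{burn},
\[
\langle\xi,A\rangle=\langle g^1,\hat A\rangle-\eta(\nabla u+\nabla u^\top),\qquad\langle\xi,B\rangle=\langle g^1,\hat B\rangle-\tfrac52\chi\nabla\theta .
\]
Divide \eqref{c2} and \eqref{c3} by $\ep_n$, again using solenoidal test fields for \eqref{c2}, and pass to the limit. \qed

We next show that $\K$ is of lower order, although $f^\ep$ is not small.

\begin{lem}\label{bil}
For $f\in X$ we have $\big\||f|_\nu\big\|_6\le C\|f\|_X$, and
\begin{equation}\label{b1}
\|\Gamma(f,h)\|_{Y_2}\le C\|f\|_X\tn h,\qquad\|\Gamma(f,h)\|_Y\le C\|f\|_X\|h\|_X .
\end{equation}
For an approximating family, every $\delta>0$ and small $\ep$,
\begin{equation}\label{b2}
\|\K h\|_{Y_2}\le\delta\tn h+C_\delta\|h\|,\qquad\|\K h\|_{Y_\infty}\le C\ep^{1/2}\|h\|_{X_\infty}.
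\end{equation}
Moreover, $\K:X\to Y$ is the sum of an operator of finite rank and an operator of norm at most $\delta$.
\end{lem}

\pf{} Let $\|f\|_X=1$, and split $f=a'+f''$ as in \eqref{split}. Since $|f|_\nu\le C\ep^{-1/2}$, we have
\[
|f|_\nu\le C|a'|+C\min\{|f''|_\nu,\ep^{-1/2}\}.
\]
The sixth power of the minimum has integral at most $\ep^{-2}\|f''\|_\nu^2\le C$. This proves the $L^6$ bound.

For any splitting $h=a'+h''$ with $a'$ in the kernel of $L$, \eqref{Gam} now gives
\begin{equation}\label{b3}
\begin{aligned}
\|\Gamma(f,h)\|_{Y_2}&\le C\|f\|_X\big(\|a'\|_3+\ep^{-1/2}\|h''\|_\nu\big),\\
\|\Gamma(f,h)\|_{Y_\infty}&\le C\ep^{1/2}\|f\|_X\|wh\|_\infty .
\end{aligned}
\end{equation}
Hence \eqref{b1} holds. Let $\Pi h$ be obtained from $Ph$ by a finite rank spectral projection of the Neumann Laplacian. This projection is orthogonal in both $L^2$ and $H^1$. If its rank is large, interpolation gives $\|(1-\Pi)a'\|_3\le\delta\|a'\|_{H^1}$. Also $\|\Pi h\|_3+\|w\Pi h\|_\infty\le C_\delta\|h\|$. Apply \eqref{b3} to $h-\Pi h$ and to $\Pi h$ separately. The boundary part of $\K h$ is $O(\ep^{1/2}\tn h)$ in $Y_2$ and $O(\ep\|h\|_{X_\infty})$ in $Y_\infty$. The remaining assertions follow. \qed

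We shall also use the following consequence of \eqref{Gam} and \eqref{b1}. Suppose that $\|f_n\|_X$ and $\tn{h_n}$ are bounded, and that $f_n\to f$ and $h_n\to h$ in $\|\cdot\|_\nu$. Then $\nu^{-1/2}\Gamma(f_n,h_n)$ is bounded in $L^2$ and converges in $L^1_xL^2_v$. Hence
\begin{equation}\label{wk}
\Gamma(f_n,h_n)\rightharpoonup\Gamma(f,h).
\end{equation}

\pf{ of Theorem \ref{res}} Let $\B(\lambda)h=G$ and $\re\lambda\ge-\kappa_0$. Lemmas \ref{basic} and \ref{infty}, with \eqref{b2}, give
\begin{equation}\label{gard}
\tn h\le C(\|G\|_{Y_2}+\|h\|),\qquad\|h\|_X\le C(\|G\|_Y+\|h\|).
\end{equation}
The first holds for finite energy solutions, and the second for $h\in X$.

(i) It suffices, for the estimates, to prove $\|h\|\le C\|G\|_{Y_2}$ on $\Lambda$. If this fails, there are $\ep_n\to0$, $\lambda_n\in\Lambda$ and solutions $h_n$ with $\|h_n\|=1$ and $\|G_n\|_{Y_2}\to0$. By \eqref{gard} and \eqref{b2}, Lemma \ref{lim} applies to $\A(\lambda_n)h_n=G_n+\K h_n$. The limit $a$ has norm $1$. So $\lambda_n$ is bounded, and we may assume that $\lambda_n\to\lambda\in\Lambda$.

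By \eqref{wk}, $g^0=0$ and $g^1=2\Gamma(a^0,a)$. By \eqref{burn}, the first limit equation is $(\lambda+\LL)u=0$, so $u=0$. The second then reduces to \eqref{theta}, so $\theta=\rho=0$. This is a contradiction.

The equation $\B(\lambda)h=G$ is equivalent to $(I-S(\lambda)\K)h=S(\lambda)G$. By Lemma \ref{bil}, $I-S(\lambda)\K$ is Fredholm of index zero for all $\re\lambda\ge-\kappa_0$. Thus uniqueness implies existence.

(ii) Take an arbitrarily small closed disc about $\lambda_0$ whose boundary avoids $\Sigma$. Suppose that, along a sequence $\ep_n\to0$, it contains no eigenvalue. Then $\B(\lambda)^{-1}$ is holomorphic on the disc. By (i) and the maximum principle, it is bounded at $\lambda_0$ uniformly in $n$. Choose $\phi\neq0$ with $(\bar\lambda_0+\LL^*)\phi=0$, and solve $\B(\lambda_0)h_n=\ep_n(\phi\cdot v)\sm$. Lemma \ref{lim} produces $u$ with $(\lambda_0+\LL)u=\phi$. Pairing with $\phi$ gives $\|\phi\|^2=0$, a contradiction. \qed

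\section{Proofs of Lemma \ref{steady} and Theorem \ref{stab}}

In \cite{EGKM2} the positivity of a steady state is deduced from its stability. We need an argument that also covers unstable and periodic solutions. As in the work of Arkeryd and Nouri, we estimate the negative part.

\begin{lem}\label{pos}
There is $\delta_*>0$ with the following property. Let $f$ be a real solution of \eqref{f} on $(t_0,t_1)$, with $s$ near $1$ and $\ep\sup_t\|f\|_{X_\infty}\le\delta_*$. If $t_0=-\infty$ or $F(t_0)\ge0$, then $F\ge0$.
\end{lem}

\pf{} Write $F=F^+-F^-$ and $q=F^-/\sm$. The function $wq$ is bounded. We have $F\ge0$ for $|v|\le R$, where $R\to\infty$ as $\delta_*\to0$. On $\gamma_-$ we have $F=M_w(1+\ep z(f))/\sqrt{2\pi}\ge0$. The collision frequency of $F$ is at least $(1-C\delta_*)\nu$.

The gain term satisfies $Q_+(F,F)\ge-2Q_+(F^+,F^-)$. By \eqref{Gam} and \eqref{Kk},
\[
w\mu^{-1/2}Q_+(F,F)\ge-2w\Gamma_+(\sm+\ep|f|,q)\ge-C(1+\delta_*\nu)\sup wq .
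\]
Integrate the equation for $wF/\sm$ backward along a characteristic. Stop when it reaches the wall, the initial time or the set $|v|\le R$; in each case $F\ge0$ there. If it never stops, the damping removes the contribution from $t=-\infty$. Along this path $\nu\ge cR$, and therefore
\[
\sup wq\le C(R^{-1}+\delta_*)\sup wq .
\]
For small $\delta_*$ this gives $q=0$. \qed

\pf{ of Lemma \ref{steady}} Define $\tilde f=a^0+h^0$ by
\[
h^0=S(0)\big(\Gamma(a^0,a^0)+\ep\Phi\cdot v\sm-\T a^0,\ m_\ep-m_0\big).
\]
By \eqref{a0} the data are bounded in $Y$, so $h^0$ is bounded in $X$. Since $a^0$ solves \eqref{ns}, Lemma \ref{lim} and \eqref{burn} show that every limit of $h^0$ solves the homogeneous Stokes and Laplace problems. Thus $\|h^0\|_\nu\to0$, and $\tilde f$ is an approximating family. Interpolation with the $L^6$ bound gives $\||h^0|_\nu\|_4\to0$. Hence
\[
E=\big(\Gamma(\tilde f,\tilde f)-\Gamma(a^0,a^0),\ \ep m_\ep z(\tilde f)\big)\to0\quad\text{in }Y.
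\]

Let $\B$ be the linearization at $\tilde f$. The steady problem for $f=\tilde f+h$ is
\[
\B(0)h=E+\Gamma(h,h)+(s-1)\big(\Gamma(f,f)-\ep^{-1}Lf\big).
\]
By Theorem \ref{res}, \eqref{b1} and \eqref{triv}, this is solved by contraction in a small ball $\|h\|_X\le\delta$, for complex $s$ near $1$, uniformly in $\ep$. The solution is holomorphic in $s$, and it is real for real $s$.

For real $s$, apply Lemma \ref{lim} for $sQ$ to $f-a^0$, and use \eqref{wk}. Every limit of $f$ is a steady solution of \eqref{ns} within $C\delta$ of $a^0$ in $H^1$. Hence it equals $a^0_s$. Finally $\ep\|f\|_{X_\infty}\le C\ep^{1/2}$, so $F\ge0$ by Lemma \ref{pos}. \qed

We now convert the resolvent bound into decay, following the scheme of \cite{HKNT}. With norms in time taken over $(0,\infty)$, set
\begin{align*}
\E(h)&=\sup_te^{\kappa t}\big(\|h\|+\ep^{3/2}\|h\|_{X_\infty}\big)+\big\|e^{\kappa t}\tn h\big\|_{L^2_t},\\
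\mathcal F(g)&=\big\|e^{\kappa t}\|g\|_{Y_2}\big\|_{L^2_t}+\ep^{3/2}\sup_te^{\kappa t}\|g\|_{Y_\infty}.
\end{align*}

\begin{lem}\label{decay}
Assume the hypotheses of Theorem {\rm\ref{stab}(i)}. Let $h_0$ have zero mass and let $Pg=0$. The problem $\ep\partial_th+\B(0)h=g$, $h(0)=h_0$, has a unique solution that is bounded on finite time intervals, and
\[
\E(h)\le C(\|h_0\|_*+\mathcal F(g)).
\]
\end{lem}

\pf{} Consider the integrated equation for $(h,z)$ on a time interval of length $\delta\ep^2$. The term $Kh$ contributes an operator of norm $O(\delta)$, and $\K$ one of norm $O(\ep^{1/2})$. The dependence of $z$ on itself is small by \eqref{bounce}. So the equation is a contraction in the norm $\sup(w|h|)+C_1\sup|z|$ for a large $C_1$. Repeating this gives existence and uniqueness. The mass is conserved.

\emph{Step 1: the energy inequality.} We claim that a bounded solution of $\ep\partial_tH+\A(0)H=G$ on $(0,T)$ satisfies
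\begin{equation}\label{E1}
\sup_t\|H\|^2+\int_0^T\big(\tn H^2+\D(H)^2\big)dt\le C\|H(0)\|^2+C\int_0^T\|G\|_{Y_2}^2dt .
\end{equation}
The time dependent form of \eqref{en} gives
\[
\sup_t\|H\|^2+\int\D(H)^2\le C\|H(0)\|^2+C\int\big(\|G\|_{Y_2}^2+\|G\|_{Y_2}\tn H+\ep\tn H^2\big).
\]
It therefore suffices to prove
\begin{equation}\label{E2}
\int\tn H^2\le C\sup_t\|H\|^2+C\int\big(\D(H)^2+\|G\|_{Y_2}^2\big).
\end{equation}

On intervals of length $\ep^2$ at the two ends of $(0,T)$, use $\|PH\|_{1,\ep}\le\ep^{-1}\|PH\|$. If $T>2\ep^2$, take a cutoff $\vartheta$ that vanishes at $0$ and $T$, equals $1$ on $[\ep^2,T-\ep^2]$, and satisfies $|\vartheta'|\le\ep^{-2}$. Apply \eqref{m1} to the Fourier transform in time of $\vartheta H$. The additional source $\ep\vartheta'H$ satisfies $\int\|\ep\vartheta'H\|^2\le2\sup\|H\|^2$. By Plancherel's theorem, $\int\|PH\|_{1,\ep}^2$ is bounded by the right side of \eqref{E2}. The multiplier used for \eqref{m2} then bounds $\int\|z(H)\|_{L^2(\partial\Omega)}^2$ in the same way. This proves \eqref{E2} and \eqref{E1}.

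Let $I^2=\|h_0\|^2+\int_0^\infty e^{2\kappa t}\|g\|_{Y_2}^2dt$. Apply \eqref{E1} to $H=e^{-\sigma t}h$, where $\sigma\ge-\kappa$. By \eqref{b2} and \eqref{triv},
\begin{equation}\label{E3}
\sup_t\|H\|^2+\int_0^T\big(\tn H^2+\D(H)^2\big)dt\le CI^2+C(1+\sigma^2)\int_0^T\|H\|^2dt .
\end{equation}
For $\sigma=0$, Gronwall's inequality gives $\|h(t)\|\le Ce^{Ct}I$. Hence
\begin{equation}\label{E4}
\int_0^\infty e^{-2\sigma t}\|h\|^2dt\le CI^2
\end{equation}
holds for a large $\sigma$ that is independent of $\ep$.

\emph{Step 2: the lower order term.} Suppose that \eqref{E4} holds for some $\sigma$, and let $\sigma-\delta\ge-\kappa$. Put $\vartheta=\min\{t,1\}e^{\delta\min\{t,T\}}$, and extend $\vartheta H$ by zero to $t<0$. It satisfies
\[
\ep\partial_t(\vartheta H)+\B(\sigma)(\vartheta H)=\vartheta e^{-\sigma t}g+\ep\vartheta'H .
\]
By \eqref{E3}, its Fourier transform is, for almost every $\tau$, a finite energy solution of the resolvent problem at $\lambda=\sigma+i\tau$. Apply Theorem \ref{res} with $\Lambda=\{\re\lambda\ge-\kappa\}$, and then Plancherel's theorem. Since $|\vartheta'|\le\delta\vartheta+e^\delta1_{t<1}$, we obtain
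\[
\int\|\vartheta H\|^2\le CI^2+C\int\|\vartheta'H\|^2\le CI^2+C_2\delta^2\int\|\vartheta H\|^2 .
\]
The constant $C_2$ does not depend on $\sigma$, $T$ or $\ep$. If $C_2\delta^2\le\frac12$, we absorb the last term and let $T\to\infty$. This gives \eqref{E4} for $\sigma-\delta$. After a number of steps independent of $\ep$, we reach $\sigma=-\kappa$.

Now \eqref{E3} with $\sigma=-\kappa$ bounds the $L^2$ terms of $\E(h)$. For the remaining term, apply Lemma \ref{infty} to $e^{\kappa t}h$ on finite intervals, with $\lambda=-\kappa$, and absorb $\K$ by \eqref{b2}. \qed

\pf{ of Theorem \ref{stab}} The perturbation satisfies $\ep\partial_th+\B(0)h=\Gamma(h,h)$.

(i)(a) Split $h=Ph+h^\perp$, and split $k$ as in \eqref{split}. Then \eqref{Gam} gives
\[
\|\Gamma(h,k)\|_{Y_2}\le C\big(\|Ph\|_3+\ep\|wh\|_\infty\big)\tn k+C\ep\|wk\|_\infty\tn h .
\]
Since $\|Ph\|_3\le C\|h\|^{2/3}\|wh\|_\infty^{1/3}$, this and \eqref{Gam} imply
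\[
\mathcal F(\Gamma(h,k))\le C\ep^{-1/2}\E(h)\E(k).
\]
By Lemma \ref{decay}, the problem is solved by contraction in the ball $\E(h)\le C\|h_0\|_*$, if $\delta$ is small.

(i)(b) Consider the functions $h=h_0+\int_0^tk$ for which
\[
\mathcal N(h)=\sup_te^{\kappa t}\|h\|_X+\E(k)
\]
is finite. Given such an $h$, let $\tilde k$ solve the problem of Lemma \ref{decay} with initial value $h_1$ and source $2\Gamma(h,k)$. Note that $h_1$ has zero mass, by its defining equation. By \eqref{b1} and \eqref{b3},
\[
\E(\tilde k)\le C(\|h_1\|_*+\mathcal N(h)^2).
\]
Put $\tilde h=h_0+\int_0^t\tilde k$. Integrate the equation for $\tilde k$ in time, and use the equation defining $h_1$. This gives $\B(0)\tilde h=\Gamma(h,h)-\ep\tilde k$. By Theorem \ref{res} at $\lambda=0$,
\[
\|\tilde h(t)\|_X\le C(\|h(t)\|_X^2+\|\tilde k(t)\|_*).
\]
Thus $\mathcal N(\tilde h)\le C(\|h_1\|_*+\mathcal N(h)^2)$. The same computation applies to differences. So $h\mapsto\tilde h$ is a contraction on the set $\mathcal N(h)\le C(\|h_0\|_X+\|h_1\|_*)$, which contains $e^{-2\kappa t}h_0$ if $C$ is large. Its fixed point is the desired solution.

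In both cases $\ep\|f\|_{X_\infty}\le C(\delta+\ep^{1/2})$, so Lemma \ref{pos} gives the last assertion of (i).

(ii) By Theorem \ref{res}(ii) there is an eigenvalue $\lambda=\lambda^\ep$ with $\re\lambda\ge\frac34\sigma_*$. Let $\phi$ be an eigenfunction with $\|\phi\|_X=1$. By \eqref{gard} we have $\|\phi\|\ge c$. After multiplying $\phi$ by a phase, we may assume that $\|\re\phi\|\ge c/2$. We seek
\[
h=\sum_{j,l\ge0,\ j+l\ge1}h_{jl}\,e^{(j\lambda+l\bar\lambda)t},\qquad h_{10}=\beta\phi,\quad h_{01}=\beta\bar\phi,
\]
where $\beta>0$. For $j+l\ge2$ the equations are
\[
\B(j\lambda+l\bar\lambda)h_{jl}=\sum\Gamma(h_{j'l'},h_{j-j',l-l'}).
\]
The exponents lie in $\Lambda=\{\re\lambda\ge\frac32\sigma_*\}$, where $\B^{-1}$ is uniformly bounded. By \eqref{b1}, contraction in $\ell^1(X)$ gives a solution with $\sum_{j+l\ge2}\|h_{jl}\|_X\le C\beta^2$, for small $\beta$ independent of $\ep$. Uniqueness gives $h_{lj}=\overline{h_{jl}}$, so $h$ is real.

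For $t\le0$ we have $\|h(t)\|_X\le C\beta e^{\sigma_*t/2}$. Moreover $\|Ph(0)\|\ge c\beta-C\beta^2-C\ep$. Fix a small $\beta$. Nonnegativity follows from Lemma \ref{pos}. \qed

\section{Proofs of Theorem \ref{hopf} and Corollary \ref{cor}}

The linearization of \eqref{f} at $f^\ep_s$ is
\[
\B_s(\lambda)h=\A(\lambda)h+\big((s-1)\ep^{-1}Lh-2s\Gamma(f^\ep_s,h),\ -\ep m_\ep z(h)\big).
\]
By Lemma \ref{steady}, Cauchy's estimate, \eqref{triv} and \eqref{b1}, for $s$ and $s'$ near $1$ we have
\begin{equation}\label{lip}
\|(\B_s(\lambda)-\B_{s'}(\lambda'))h\|_Y\le C(|\lambda-\lambda'|+|s-s'|)\|h\|_X .
\end{equation}
For $\lambda=ij\omega$, a change of $\omega$ is multiplied by $j$. This is why we invert the operator at the actual frequency $\omega$, and not at $\omega_0$.

\pf{ of Theorem \ref{hopf}} \emph{Step 1: the linear problem.} By (H), for small $\delta_1$ the closed set
\[
\Lambda=\{ij\omega;\ j\in\mathbb Z\setminus\{\pm1\},\ |\omega-\omega_0|\le\delta_1\}
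\]
is disjoint from $\Sigma$. By Theorem \ref{res} and \eqref{lip}, $\B_s(\lambda)^{-1}$ is uniformly bounded for $\lambda\in\Lambda$ and $s$ near $1$.

For $j=1$, put $e=(\varphi\cdot v)\sm$ and consider the problem
\begin{equation}\label{bord}
\B_s(\lambda)h=G+d\,\ep e,\qquad[h]_+=b,
\end{equation}
for $(h,d)\in X\times\mathbb C$. We claim that it is uniquely solvable for $(\lambda,s)$ in a fixed complex neighborhood of $(i\omega_0,1)$, with
\[
\|h\|_X+|d|\le C(\|G\|_Y+|b|).
\]
By \eqref{lip} it suffices to treat $(\lambda,s)=(i\omega_0,1)$. The problem is Fredholm of index zero, by Lemma \ref{bil}, so only the estimate is needed. If it fails, \eqref{gard} provides a sequence with $\ep_n\to0$, $\|h_n\|+|d_n|=1$ and $\|G_n\|_Y+|b_n|\to0$. By Lemma \ref{lim}, a limit satisfies
\[
(i\omega_0+\LL)u=d\varphi,\qquad(u,\varphi^*)=0 .
\]
Pairing with $\varphi^*$ gives $d=0$. Then $u=0$ by simplicity, and $\theta=\rho=0$ by \eqref{theta}. This contradiction proves the claim.

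Let $d^\ep(\lambda,s)$ be the value of $d$ for $G=0$ and $b=1$. It is holomorphic and uniformly bounded. For real $s$, Lemma \ref{lim} shows that it converges to the number $d^0(\lambda,s)$ determined by
\[
(\lambda+\LL_s)u=d^0\varphi,\qquad(u,\varphi^*)=1 .
\]
By Vitali's theorem, the convergence is locally uniform, together with all derivatives. We have $d^0(\lambda,1)=\lambda-i\omega_0$ and $d^0(\lambda(s),s)=0$. So the differential of $(\omega,s)\mapsto d^0(i\omega,s)$ at $(\omega_0,1)$ is
\[
J(\dot\omega,\dot s)=i\dot\omega-\lambda'(1)\dot s .
\]
By (H), $J:\R^2\to\mathbb C$ is invertible.

\emph{Step 2: the Lyapunov--Schmidt reduction.} For $m=0,1$, let $W^m$ be the space of sequences $k=(k_j)$ with $k_{-j}=\overline{k_j}$ and
\[
\|k\|_{W^m}=\sum_j(1+|j|)^m\|k_j\|_X<\infty .
\]
Define $Z^m$ in the same way with $Y$ in place of $X$. Put $\Gamma(k,k)_j=\sum_l\Gamma(k_l,k_{j-l})$. By \eqref{b1}, $\Gamma:W^m\times W^m\to Z^m$ is bounded uniformly in $\ep$. For real $(\beta,\omega,s)$ we solve
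\begin{equation}\label{LS}
\B_s(ij\omega)k_j=\beta s\,\Gamma(k,k)_j+\delta_{j1}d\,\ep e\quad(j\ge0),\qquad[k_1]_+=1,
\end{equation}
for $(k,d)$. If $d=0$, then $f=f^\ep_s+\beta\sum k_je^{ij\omega t}$ solves \eqref{f}.

By Step 1, \eqref{LS} takes the form
\[
(k,d)=\big(k^0(\omega,s),d^\ep(i\omega,s)\big)+\beta s\,\mathcal S(\omega,s)\Gamma(k,k).
\]
Here $k^0$ has only the modes $j=\pm1$, and it is uniformly bounded and Lipschitz in $(\omega,s)$. The operator $\mathcal S(\omega,s):Z^m\to W^m\times\mathbb C$ is uniformly bounded for $m=0,1$. The resolvent identity and \eqref{lip} give
\[
\|\mathcal S(\omega,s)-\mathcal S(\omega',s')\|_{Z^1\to W^0\times\mathbb C}\le C(|\omega-\omega'|+|s-s'|).
\]
For $|\beta|\le\beta_0$, contraction gives a unique $k$ in a fixed ball of $W^1$. We compare two such solutions in the weaker space $W^0$:
\[
\|k-k'\|_{W^0}\le C(|\beta-\beta'|+|\omega-\omega'|+|s-s'|)+C\beta_0\|k-k'\|_{W^0}.
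\]
For small $\beta_0$, the solution $k$ is therefore Lipschitz in $(\beta,\omega,s)$ with values in $W^0$. It follows that
\[
d=d^\ep(i\omega,s)+\beta\,b^\ep(\beta,\omega,s),
\]
where $b^\ep$ is bounded and Lipschitz, uniformly in $\ep$.

Choose a small closed disc about $(\omega_0,1)$, and then take $\beta_0$ and $\ep_0$ small. By the $C^1$ convergence of $d^\ep$, the map $(\omega,s)\mapsto(\omega,s)-J^{-1}d$ is a contraction of this disc. Its fixed point $(\omega^\ep(\beta),s^\ep(\beta))$ is uniformly Lipschitz in $\beta$, and it gives the required solution. Since $k_1\ne0$, the minimal period is $2\pi/\omega$ for $\beta\ne0$. For $\beta=0$, $k_1$ is an eigenfunction. Lemma \ref{pos} gives $F\ge0$.

\emph{Step 3: the limit.} Fix $\beta$. Along a subsequence, $\omega^\ep$ and $s^\ep$ converge, and each $k_j$ converges in $L^2$ by Lemma \ref{lim}. The bound in $W^1$ makes the tails of the series uniformly small. So $k$ converges in $\ell^1(\mathbb Z;L^2)$, and \eqref{wk} applies to $\Gamma(k,k)_j$. By \eqref{lip}, Lemma \ref{lim} and \eqref{burn}, the limit solves the Fourier form of \eqref{ns}, with the same normalization. It satisfies $\sum(1+|j|)\|k_j\|_{H^1}\le C$.

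The two contractions of Step 2 apply also to this limit problem. There $X$ is replaced by $H^1$, and the sources are divergences of the $L^2$ functions $u\otimes u$ and $u\theta$. They produce the classical Hopf branch and, after decreasing $\beta_0$, show that the limit is unique. Hence the whole family converges. The convergence is uniform in $\beta$ because of the uniform Lipschitz bounds. \qed

\pf{ of Corollary \ref{cor}} (i) By Proposition \ref{known}(i) we have $\Sigma\subset\{\re\lambda<-\kappa\}$ for some $\kappa\in(0,\kappa_0]$. Apply Lemma \ref{steady} and Theorem \ref{stab}(i).

(ii) The steady flow is $u^0_s=s\eta\mathcal R_*(1-x_2^2)e_1$, and its Reynolds number is $s^2\mathcal R_*$. Let $X^{(j)}$ and $Y^{(j)}$ be the subspaces of functions of the form $e^{-ij\alpha x_1}g(x_2,v)$. The operators $S(\lambda)$ and $\Pi$ commute with translations in $x_1$ and $x_3$, and $\Gamma$ maps $X^{(j)}\times X^{(l)}$ into $Y^{(j+l)}$. If $f^\ep\in X^{(0)}$, the proof of Theorem \ref{res}(i) therefore applies in $X^{(j)}$. In that space it involves only the eigenvalues of $-\LL$ in the $j$th mode.

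In the mode $j=0$ the operator $\LL$ is $-\eta\partial_{x_2}^2$. So the proof of Lemma \ref{steady} gives $f^\ep_s\in X^{(0)}$. For $j\ne0$ the component $u_3$ decouples and is damped, and $(u_1,u_2)$ is governed by the Orr--Sommerfeld problem with wave number $j\alpha$. By Proposition \ref{known}(ii), the mode $j=1$ has the simple eigenvalue
\[
\lambda(s)=i\alpha s\eta\mathcal R_*\,\overline{c(s^2\mathcal R_*)},
\]
and it satisfies
\[
\lambda(1)=i\omega_0,\qquad\re\lambda'(1)=2\alpha\eta\mathcal R_*^2\,{\rm Im}\,c'(\mathcal R_*)\neq0 .
\]
Also, $ij\omega_0$ is not an eigenvalue in the $j$th mode for $|j|\ge2$. For large $|j|$, the points $ij\omega$ lie outside $\Sigma$ altogether. Thus $\B_s(ij\omega)$ has a uniformly bounded inverse on $Y^{(j)}$ for $j\ne\pm1$, and \eqref{bord} is uniformly solvable in $X^{(1)}$.

We may now repeat the proof of Theorem \ref{hopf} with $k_j\in X^{(j)}$. The resulting solutions depend on $(t,x_1)$ only through $\omega t-\alpha x_1$, so they are travelling waves. Finally, $\re\lambda(s)>0$ on one side of $s=1$. There Theorem \ref{stab}(ii), for $sQ$, applies to $f^\ep_s$. \qed

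\end{document}
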